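\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Three-dimensional homogeneous ANRs are homology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every homogeneous, locally compact absolute neighborhood retract of dimension three is a generalized $3$-manifold.
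This settles the modified Bing--Borsuk conjecture in dimension three, the lowest dimension in which it was open, and it implies that no three-dimensional compact absolute retract is homogeneous.
The proof treats local homology as a q-tame persistence module: we embed it in the image of a single structure map, associated with an arc, and we bound the rank of that map.
In higher dimensions we do not settle the conjecture, but the same argument shows that local homology over a field vanishes in degrees up to three whenever the cohomological dimension over that field is at least four.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivations and context}

A space is \emph{homogeneous} if its homeomorphism group acts transitively on it.
A \emph{Euclidean neighborhood retract} (ENR) is a locally compact, finite-dimensional, separable metric absolute neighborhood retract (ANR).
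Every connected manifold is a homogeneous ENR.
In 1965, Bing and Borsuk proved that homogeneous ENRs of dimension at most two are manifolds \cite{BB65}, and the \emph{Bing--Borsuk conjecture} asserts the same in every dimension.
Its three-dimensional case is strong enough to imply the Poincar\'e conjecture \cite{Jak80}; see \cite{HR08} for a survey.

\subsection*{Generalized manifolds}
An $n$-dimensional ENR $X$ is a \emph{generalized $n$-manifold} if, at every point $x$, the \emph{local homology} $H_j(X,X\setminus\{x\};\ZZ)$ is $\ZZ$ for $j=n$ and zero otherwise.
The recognition theory of manifolds takes this property as its starting point.
The non-resolvable generalized manifolds of \cite{BFMW96} are candidates for counterexamples to the Bing--Borsuk conjecture in high dimensions, and this led Bryant to isolate its homological part \cite{Bry02,HR08}:
\begin{quote}
\emph{Modified Bing--Borsuk conjecture.} Every homogeneous ENR of dimension $n\geq 3$ is a generalized $n$-manifold.
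\end{quote}
To our knowledge, this has not been established for any $n\geq 3$.
The same is true of a weaker statement that also goes back to Bing and Borsuk, namely that no compact absolute retract of dimension $n$ is homogeneous.

\subsection*{Consequences of homogeneity}
For a connected homogeneous ENR $X$ of dimension $n\geq 3$, the following are known:
\begin{itemize}
  \item[(R1)] A local homology class that vanishes at one point of a connected domain vanishes at all of them \cite{Bre70,Bry87}.
  \item[(R2)] Closed sets of dimension at most $n-2$ do not separate $X$ \cite{Lys76}.
  \item[(R3)] Local homology vanishes in degrees at most two \cite{Kru93}.
\end{itemize}

\subsection*{Finiteness assumptions}
Bredon proved the conjecture under the assumption that local homology is finitely generated \cite{Bre70}, and Bryant gave a second proof \cite{Bry87}.
Bryant later proved it under the assumption that local homology is constant along paths, a condition called homological arc-homogeneity \cite{Bry06}.
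Neither assumption holds for ENRs in general.
In dimension three, (R3) leaves one group to be understood, and the difficulty is that this group might have infinite rank.

\subsection*{Local homology as a q-tame module}
A persistence module is \emph{q-tame} if its structure maps between strictly comparable indices have finite rank \cite{CCS16}.
Bauer, Gusel, and Scoccola \cite{BGS26} show that much of the theory of pointwise finite-dimensional modules survives for q-tame modules in several parameters, although the values of such a module can be infinite-dimensional.
Their key idea is to study a module through the images of its structure maps, which are finite-dimensional.

Local homology has this form.
It is the union of the images of the groups $H_j(X,X\setminus U)$, as $U$ shrinks to a point, and for an ENR each of these images is finitely generated.
We show that, for a homogeneous ENR and $j=3$, the whole union embeds in the image of \emph{one} structure map of another module, the homology of $X$ relative to the complement of an arc.
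We then bound the rank of this map by comparing it with a q-tame complex of sheaves.

\subsection{Contributions}

\begin{theorem}\label{theorem:main}
  Let $X$ be a homogeneous ENR of dimension three.
  Then the following hold:
  \begin{enumerate}
    \item[(P1)] The space $X$ is a generalized $3$-manifold.
    \item[(P2)] If $X$ is compact, then $H^3(X;\ZZ)\neq 0$. In particular, $X$ is not an absolute retract.
    \item[(P3)] If $X$ is compact and connected, then no compact subset $A$ with $\check H^2(A;\ZZ)=0$ separates $X$.
  \end{enumerate}
\end{theorem}

Property (P1) is the modified Bing--Borsuk conjecture for $n=3$.
Properties (P2) and (P3) answer, in this dimension, the questions of Bing and Borsuk on cyclicity and separation; see \cite{Val18,Yok03} for earlier work on these.

We deduce Theorem~\ref{theorem:main} from a result that holds in all dimensions and extends (R3) by one degree.
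Here $\dim_\kk X$ denotes the cohomological dimension over a field $\kk$.

\begin{theorem}\label{theorem:fields}
  Let $X$ be a homogeneous ENR with $\dim X\geq 3$, let $x\in X$, and let $\kk$ be a field.
  Then $\dim_\kk X\geq 3$, and the following hold:
  \begin{itemize}
    \item If $\dim_\kk X=3$, then $H_j(X,X\setminus\{x\};\kk)$ is $\kk$ for $j=3$ and zero otherwise.
    \item If $\dim_\kk X\geq 4$, then $H_j(X,X\setminus\{x\};\kk)=0$ for $j\leq 3$.
  \end{itemize}
\end{theorem}

We do not prove the modified conjecture for $n\geq 4$, and we do not prove that the spaces in Theorem~\ref{theorem:main} are topological manifolds.
Remark~\ref{remark:limits} explains where the argument stops.

\subsection{Related work}
From \cite{BGS26} we take the strategy of working with q-tame objects and with the images of their structure maps.
No theorem of that paper is needed.
That the cohomology of an ENR is q-tame (Lemma~\ref{lemma:wilder}) is a classical fact going back to Wilder \cite{Wil49}.

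Proposition~\ref{proposition:continuation} is (R1), while Lemma~\ref{lemma:separation} and Proposition~\ref{proposition:low-degrees} are the forms of (R2) and (R3) that we use.
Proposition~\ref{proposition:bredon} is the argument of Bredon \cite{Bre70}.
These statements are not new, and we include their short proofs because we need them with various coefficients.
For a recent treatment of generalized manifolds through the dualizing complex, see \cite{LV26}.

The new steps are the rank bound of Section~\ref{section:bounds} and its combination with Lemma~\ref{lemma:arc}.
Together they prove, in degree three, the finiteness that \cite{Bre70,Bry87} assume.
The cone used in Proposition~\ref{proposition:rank-bound} is a sheaf version of the boundary of a symmetric complex in Ranicki's algebraic surgery \cite{Ran92}.

\section{Preliminaries}

Throughout, $X$ is an ENR and $\kk$ is a field.
For open sets $U',U\subseteq X$ we write $U'\Subset U$ if the closure of $U'$ is a compact subset of $U$.
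If $A$ is closed in $U$ and $V\subseteq U$ is open, we abbreviate singular homology as
\[H_j(V\,|\,A;R)=H_j(V,V\setminus A;R),\]
and we write $H^j_A(V;F)$ for the cohomology of a complex of sheaves $F$ with supports in $A\cap V$.
Since $X$ is locally contractible, $H^j_A(V;\kk)$ is naturally the dual of $H_j(V\,|\,A;\kk)$.
The support of a singular chain $c$ is denoted by $|c|$.

\subsection{Local Homology and the Dualizing Complex}

For a commutative ring $R$, the \emph{local homology sheaf} $\cH_j(R)$ is the sheaf associated with $U\mapsto H_j(X,X\setminus U;R)$.
Its stalk at $x$ is $H_j(X\,|\,x;R)$.
A singular $j$-chain $c$ defines a section $s_c$ over $X\setminus|\partial c|$ that vanishes outside $|c|$, and every section is locally of this form.

Let $R$ be $\ZZ$ or a field, and let $\omega_R$ be the dualizing complex of $X$.
We use the following standard facts on Borel--Moore homology; see \cite[Chapter~V]{Bre97} and \cite{Ive86}.
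\begin{enumerate}
  \item[(D1)] The complex $\omega_R$ is bounded, and its cohomology sheaf in degree $-j$ is $\cH_j(R)$.
  \item[(D2)] For $A$ closed in an open set $U$, there is an exact sequence
  \[0\to\Ext(H^{j+1}_c(A;R),R)\to H^{-j}_A(U;\omega_R)\to\Hom(H^j_c(A;R),R)\to 0,\]
  in which restriction to a smaller open set is dual to extension by zero.
  \item[(D3)] For $U$ open, $H^{-j}_c(U;\omega_R)\cong H_j(U;R)$.
\end{enumerate}
The \emph{cohomological dimension} $d=\dim_R X$ is the largest integer such that $H^d_c(U;R)\neq 0$ for some open $U$.
Compactly supported cohomology with coefficients in any sheaf of $R$-modules vanishes above degree $d$.
We have $\dim_RX\leq\dim X$, with equality for $R=\ZZ$ by Alexandroff's theorem; see \cite[Section~II.16]{Bre97}.
From (D1) and (D2) we obtain
\begin{equation}\label{equation:top}
  \cH_j(R)=0\ \text{ for } j>d,\qquad
  \Gamma(U;\cH_d(R))=H^{-d}(U;\omega_R)\cong\Hom(H^d_c(U;R),R).
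\end{equation}
In particular, if $R$ is a field then $\cH_d(R)\neq 0$.
If moreover $X$ is homogeneous, then every stalk of $\cH_d(R)$ is nonzero.

\subsection{Q-Tame Complexes}

The cohomology of a complex of sheaves is a persistence module over the poset of open sets.
The relation $\Subset$ plays the role of strict inequality.

\begin{definition}
  A bounded complex $F$ of sheaves of $\kk$-vector spaces on an open set $U_0\subseteq X$ is \emph{q-tame} if the restriction $H^j(U;F)\to H^j(U';F)$ has finite rank for all $j$ and all $U'\Subset U\subseteq U_0$.
\end{definition}

\begin{lemma}\label{lemma:wilder}
  Let $R$ be $\ZZ$ or a field, and let $U'\Subset U$.
  Then the maps
  \[H^j(U;R)\to H^j(U';R)\qquad\text{and}\qquad H^j_c(U';R)\to H^j_c(U;R)\]
  have finitely generated images.
  In particular, the constant sheaf $\kk$ and the complex $\omega_\kk$ are q-tame.

  \begin{proof}
    Embed $X$ as a closed subset of a Euclidean space, and let $r:N\to X$ be a retraction of an open neighborhood.
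    Let $K$ be the closure of $U'$.
    There is a compact polyhedron that contains $K$ and is contained in $r^{-1}(U)$.
    The inclusion $U'\to U$ factors through it, which proves the first claim.

    For the second claim, choose a compact $K'\subseteq U$ with $K\subseteq\operatorname{int}K'$, and a compact polyhedron $P\subseteq N$ that is a neighborhood of $K'$.
    The compact set $(P\cap X)\setminus\operatorname{int}K'$ is disjoint from $r^{-1}(K)$, so it lies in a compact subpolyhedron $P_0\subseteq P\setminus r^{-1}(K)$.
    The composite
    \[\big(P\cap X,\,(P\cap X)\setminus K'\big)\longrightarrow(P,P_0)\xrightarrow{\ r\ }(X,X\setminus K)\]
    is the inclusion, and by excision the first pair has the cohomology of $(X,X\setminus K')$.
    Hence the map $H^j(X,X\setminus K;R)\to H^j(X,X\setminus K';R)$ has finitely generated image.
    The map $H^j_c(U';R)\to H^j_c(U;R)$ factors through this one.
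    The statement on $\omega_\kk$ follows by (D2).
  \end{proof}
\end{lemma}

We will repeatedly estimate ranks in the following way.

\begin{lemma}\label{lemma:ranks}
  Let $E_i\to M_i\to C_i$ be exact sequences of vector spaces for $i=1,2,3$, with morphisms of sequences from the first to the second and from the second to the third.
  Then
  \[\rk(M_1\to M_3)\leq\rk(C_1\to C_2)+\rk(E_2\to E_3).\]

  \begin{proof}
    The kernel of $M_1\to C_2$ has codimension at most $\rk(C_1\to C_2)$.
    Its image in $M_2$ lies in the image of $E_2$, so its image in $M_3$ lies in the image of $E_2\to E_3\to M_3$.
  \end{proof}
\end{lemma}

\begin{corollary}\label{corollary:cones}
  The cone $Q$ of a morphism $F'\to F$ of q-tame complexes is q-tame.

  \begin{proof}
    Given $U_3\Subset U_1$, choose $U_2$ with $U_3\Subset U_2\Subset U_1$.
    Now apply Lemma~\ref{lemma:ranks} to the sequences $H^j(U_i;F)\to H^j(U_i;Q)\to H^{j+1}(U_i;F')$.
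  \end{proof}
\end{corollary}

\subsection{Unique Continuation}

The set of points at which the germ of a section vanishes is always open.

\begin{definition}
  A sheaf has \emph{unique continuation} if, for each of its sections, this set is also closed in the domain of the section.
\end{definition}

For such a sheaf, a section that vanishes at one point of a connected subset of its domain vanishes on that whole subset.
We obtain this property from the following form of the theorem of Effros.

\begin{theorem}[Effros \cite{Eff65}; see also \cite{Anc87}]\label{theorem:effros}
  Let $X$ be a homogeneous, locally compact, separable metric space.
  Let $x\in X$, let $K\subseteq X$ be compact, and let $\delta>0$.
  Then every point sufficiently close to $x$ is the image of $x$ under a homeomorphism of $X$ that moves the points of $K$ by less than $\delta$.
\end{theorem}

\begin{proposition}\label{proposition:continuation}
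  If $X$ is homogeneous, then $\cH_j(R)$ has unique continuation for all $j$ and $R$.

  \begin{proof}
    Let $c$ be a $j$-chain and let $x\notin|\partial c|$.
    Choose $\varepsilon>0$ so that the ball of radius $2\varepsilon$ around $x$ misses $|\partial c|$.
    As $X$ is an ENR, there is a $\delta>0$ such that every map $|c|\to X$ within $\delta$ of the inclusion is homotopic to it with tracks of diameter less than $\varepsilon$.

    Let $y$ be within $\varepsilon$ of $x$, and so close to $x$ that Theorem~\ref{theorem:effros} provides a homeomorphism $h$ with $h(x)=y$ that moves the points of $|c|$ by less than $\delta$.
    During the homotopy from the inclusion to $h$, the set $|\partial c|$ stays away from $y$.
    Thus $c$ and $h_*c$ define the same element of $H_j(X\,|\,y;R)$.
    In other words, the isomorphism $h_*:H_j(X\,|\,x;R)\to H_j(X\,|\,y;R)$ sends $s_c(x)$ to $s_c(y)$.
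    Hence $s_c(y)$ vanishes if and only if $s_c(x)$ does.
  \end{proof}
\end{proposition}

\begin{lemma}\label{lemma:quotient}
  Let $\mathcal F$ be a sheaf of $\kk$-vector spaces with unique continuation on a connected open set $U$, and let $\alpha$ be a nonzero section over $U$.
  Then $\alpha:\kk\to\mathcal F$ is injective, and its cokernel has unique continuation.

  \begin{proof}
    The section $\alpha$ vanishes nowhere, which gives injectivity.
    A section of the cokernel lifts, on a connected neighborhood $V$ of any point, to a section $s$ of $\mathcal F$.
    If it vanishes at some $y\in V$, then $s-\lambda\alpha$ vanishes at $y$ for some $\lambda\in\kk$, and hence on all of $V$.
  \end{proof}
\end{lemma}

\section{Algebraic Constructions: Rank Bounds}\label{section:bounds}

In this section we combine q-tameness with unique continuation.
We first show that sections of a q-tame complex can have only finitely many independent singularities along a set that does not separate.
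We then transfer this bound to the homology of $X$ relative to the complement of the set.

\subsection{Singularities of Sections}

\begin{proposition}\label{proposition:singularities}
  Let $Q$ be a q-tame complex on an open set $U$.
  Assume that its cohomology sheaves vanish in negative degrees, and that the one in degree zero has unique continuation.
  Let $A$ be closed in $U$, and let $U'\Subset U$ be such that $U'\setminus A$ is nonempty and connected.
  Then
  \[H^1_A(U;Q)\to H^1_A(U';Q)\]
  has finite rank.

  \begin{proof}
    Choose a nonempty open set $B\Subset U'\setminus A$.
    Since $Q$ has no cohomology in negative degrees, $H^0(-;Q)$ is the space of sections of its cohomology sheaf in degree zero.
    The restriction
    \[H^0(U'\setminus A;Q)\to H^0(B;Q)\]
    is injective by unique continuation, and it has finite rank by q-tameness.
    So $H^0(U'\setminus A;Q)$ is finite-dimensional.

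    Now apply Lemma~\ref{lemma:ranks} to the exact sequences
    \[H^0(V\setminus A;Q)\to H^1_A(V;Q)\to H^1(V;Q)\]
    for $V=U,U',U'$.
    It bounds the rank in question by
    \[\rk\big(H^1(U;Q)\to H^1(U';Q)\big)+\dim H^0(U'\setminus A;Q),\]
    and both terms are finite.
  \end{proof}
\end{proposition}

\subsection{Homology Relative to a Non-Separating Set}

The previous result concerns degree one.
We gain a degree by applying it to the quotient of the dualizing complex by a single local orientation.

\begin{proposition}\label{proposition:rank-bound}
  Let $X$ be homogeneous and let $d=\dim_\kk X$.
  Let $U$ be a connected open set over which $\cH_d(\kk)$ has a nonzero section.
  Let $A$ be closed in $U$ with $H^{d-2}_c(A;\kk)$ finite-dimensional, and let $U'\Subset U$ be such that $U'\setminus A$ is nonempty and connected.
  Then
  \[H_2(U'\,|\,A;\kk)\to H_2(U\,|\,A;\kk)\]
  has finite rank.

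  \begin{proof}
    Let $F$ be the restriction of $\omega_\kk[-d]$ to $U$.
    By \eqref{equation:top}, the cohomology sheaves of $F$ vanish in negative degrees, and a nonzero section $\alpha$ of $\cH_d(\kk)$ is a morphism $\kk\to F$.
    Complete it to a distinguished triangle
    \[\kk\xrightarrow{\ \alpha\ }F\longrightarrow Q\longrightarrow\kk[1].\]
    The complex $Q$ is q-tame by Lemma~\ref{lemma:wilder} and Corollary~\ref{corollary:cones}.
    By Proposition~\ref{proposition:continuation} and Lemma~\ref{lemma:quotient}, it has no cohomology in negative degrees, and its cohomology sheaf $\cH_d(\kk)/\kk\alpha$ in degree zero has unique continuation.
    Thus Proposition~\ref{proposition:singularities} applies to $Q$.

    Consider the exact sequences
    \[H^1_A(V;Q)\to H^2_A(V;\kk)\to H^2_A(V;F)\]
    for $V=U,U,U'$.
    By (D2), the space $H^2_A(U;F)=H^{2-d}_A(U;\omega_\kk)$ is dual to $H^{d-2}_c(A;\kk)$.
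    Lemma~\ref{lemma:ranks} therefore gives
    \[\rk\big(H^2_A(U;\kk)\to H^2_A(U';\kk)\big)\leq\dim H^{d-2}_c(A;\kk)+\rk\big(H^1_A(U;Q)\to H^1_A(U';Q)\big)<\infty.\]
    The map on the left is the transpose of the map in the statement.
  \end{proof}
\end{proposition}

\begin{remark}
  The following picture may be helpful when $d=3$ and $A$ is an arc.
  A class in $H^2_A(U;\kk)$ measures how loops wind around the arc.
  Up to finitely many linear conditions, it is the monodromy of a multivalued local orientation that changes by multiples of $\alpha$ along such loops, like a logarithm.
  By unique continuation, this logarithm is determined by its restriction to a fixed small open set away from the arc.
  By q-tameness, only a finite-dimensional space of such restrictions is available.
\end{remark}

\section{Geometric Constructions}

In this section we prove Theorem~\ref{theorem:fields} and property (P1).
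The components of a homogeneous ENR are open, homogeneous, and homeomorphic to each other.
We may therefore assume, and do assume throughout the section, that $X$ is a \emph{connected} homogeneous ENR of dimension $n\geq 3$.

\subsection{Subsets of Dimension One}

We first check that arcs satisfy the connectivity hypothesis of Proposition~\ref{proposition:rank-bound}.

\begin{lemma}\label{lemma:good-field}
  There is a prime $p$ with $\dim_{\FF_p}X=n$.

  \begin{proof}
    Choose an open set $U$ with $H^n_c(U;\ZZ)\neq 0$.
    There is some $U'\Subset U$ for which the image of $H^n_c(U';\ZZ)\to H^n_c(U;\ZZ)$ is nonzero.
    This image is finitely generated by Lemma~\ref{lemma:wilder}, so it surjects onto $\FF_p$ for some $p$.
    Hence $H^n_c(U';\ZZ)\otimes\FF_p$ is nonzero, and it embeds in $H^n_c(U';\FF_p)$.
  \end{proof}
\end{lemma}

\begin{lemma}\label{lemma:separation}
  Let $W\subseteq X$ be nonempty, open, and connected, and let $A$ be closed in $W$ with $\dim A\leq 1$.
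  Then $W\setminus A$ is nonempty and connected.

  \begin{proof}
    By homogeneity and the countable sum theorem, every nonempty open subset of $X$ has dimension $n$.
    So $A$ is nowhere dense.
    Suppose that $W\setminus A$ is the disjoint union of nonempty open sets $V_1$ and $V_2$.
    Their closures cover the connected set $W$, so they have a common point $x\in W$.

    Let $\kk=\FF_p$ be as in Lemma~\ref{lemma:good-field}.
    Choose a connected open neighborhood $U\subseteq W$ of $x$ with a nonzero, hence nowhere vanishing, section $\alpha$ of $\cH_n(\kk)$.
    Consider the section over $U\setminus A$ that equals $\alpha$ on $U\cap V_1$ and zero on $U\cap V_2$.
    By \eqref{equation:top}, the obstruction to extending it over $U$ lies in $H^{1-n}_A(U;\omega_\kk)$.
    This space is dual to $H^{n-1}_c(A\cap U;\kk)$, which vanishes because $n-1>\dim A$.
    The extension vanishes on $U\cap V_2$ but not on $U\cap V_1$, contradicting Proposition~\ref{proposition:continuation}.
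  \end{proof}
\end{lemma}

\begin{proposition}\label{proposition:low-degrees}
  We have $\cH_j(R)=0$ for all $j\leq 2$ and all $R$.

  \begin{proof}
    Let $x\in X$, and choose an open neighborhood $B\neq X$ of $x$.
    By excision, an element of $H_j(X\,|\,x;R)$ is represented by a chain $c$ in $B$ with boundary in $B\setminus\{x\}$.

    We can arrange that $\dim|\partial c|\leq 1$.
    This is automatic for $j\leq 1$, so let $j=2$.
    Any path in $B\setminus\{x\}$ can be subdivided so that each piece lies in a connected open set that contracts in $B\setminus\{x\}$.
    Within these sets, we replace each piece by an arc or a constant path with the same endpoints.
    This shows that $\partial c$ is homologous in $B\setminus\{x\}$ to a cycle carried by finitely many arcs and points, and we add the homology to $c$.

    Now $X\setminus|\partial c|$ is connected by Lemma~\ref{lemma:separation}, and $s_c$ vanishes on the nonempty set $X\setminus B$.
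    By Proposition~\ref{proposition:continuation}, it vanishes at $x$.
  \end{proof}
\end{proposition}

\subsection{Local Homology along an Arc}

We now embed local homology in the image of a structure map.

\begin{lemma}\label{lemma:arc}
  Let $U\subseteq X$ be open, and let $\gamma$ be a closed subset of $U$ that is homeomorphic to $\mathbb R$.
  Let $x\in\gamma$, and let $U'\subseteq U$ be an open neighborhood of $x$.
  Then $H_3(X\,|\,x;\kk)$ embeds in the image of
  \[H_2(U'\,|\,\gamma;\kk)\to H_2(U\,|\,\gamma;\kk).\]

  \begin{proof}
    We omit the coefficients.
    Write $\gamma=\gamma_-\cup\gamma_+$ as the union of two closed half-lines that meet in $x$.
    The open sets $U\setminus\gamma_\pm$ have union $U\setminus\{x\}$ and intersection $U\setminus\gamma$, so there is an exact Mayer--Vietoris sequence
    \[H_3(U\,|\,\gamma_-)\oplus H_3(U\,|\,\gamma_+)\longrightarrow H_3(U\,|\,x)\xrightarrow{\ \partial\ }H_2(U\,|\,\gamma).\]

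    We claim that the first map is zero.
    A class in $H_3(U\,|\,\gamma_+)$ is represented by a chain $c$ in $U$ whose boundary misses $\gamma_+$.
    The section $s_c$ is then defined on an open set containing the connected set $\gamma_+$.
    Since $\gamma_+$ is closed in $U$ and not compact, it contains a point outside $|c|$, and there $s_c$ vanishes.
    By Proposition~\ref{proposition:continuation}, we get $s_c(x)=0$.
    The same argument applies to $\gamma_-$, which proves the claim.

    Thus $\partial$ is injective.
    The Mayer--Vietoris sequence is natural for the inclusion of $U'$, and by excision $H_3(U'\,|\,x)\cong H_3(U\,|\,x)\cong H_3(X\,|\,x)$.
    Hence $\partial$ factors through $H_2(U'\,|\,\gamma)$.
  \end{proof}
\end{lemma}

\begin{proposition}\label{proposition:finite}
  The stalks of $\cH_3(\kk)$ are finite-dimensional.

  \begin{proof}
    Choose an arc $J\subseteq X$ and a point $x\in J$ other than its endpoints.
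    By homogeneity, it suffices to treat the stalk at $x$.
    Let $d=\dim_\kk X$, and let $U_0$ be a connected open neighborhood of $x$ with a nowhere vanishing section of $\cH_d(\kk)$.
    Choose an open subarc $\gamma\cong\mathbb R$ of $J$ with $x\in\gamma\subseteq U_0$, and let $U$ be the component of the open set $U_0\setminus(J\setminus\gamma)$ that contains $\gamma$.
    Then $\gamma=J\cap U$ is closed in $U$.

    Let $U'\Subset U$ be a connected open neighborhood of $x$.
    The set $U'\setminus\gamma$ is nonempty and connected by Lemma~\ref{lemma:separation}, and $H^{d-2}_c(\gamma;\kk)$ has dimension at most one.
    By Proposition~\ref{proposition:rank-bound}, the image of $H_2(U'\,|\,\gamma;\kk)\to H_2(U\,|\,\gamma;\kk)$ is finite-dimensional.
    By Lemma~\ref{lemma:arc}, it contains a copy of $H_3(X\,|\,x;\kk)$.
  \end{proof}
\end{proposition}

\subsection{Local Constancy}

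With finiteness in hand, we can run Bredon's argument.

\begin{proposition}\label{proposition:bredon}
  Let $m$ be the least integer with $\cH_m(\kk)\neq 0$, and assume that the stalks of $\cH_m(\kk)$ are finite-dimensional.
  Then $m=\dim_\kk X$, and $\cH_m(\kk)$ is locally constant of rank one.

  \begin{proof}
    By homogeneity, all stalks have the same dimension $r\geq 1$.
    Extend a basis of one stalk to sections over a connected open set $U$.
    By unique continuation, these sections are linearly independent at every point of $U$.
    Hence $\cH_m(\kk)$ is constant of rank $r$ on $U$.
    Let $d=\dim_\kk X$.
    After shrinking $U$, we may assume that $\cH_d(\kk)$ has a nonzero section over $U$, so that $H^d_c(U;\kk)\neq 0$ by \eqref{equation:top}.

    By (D1) and (D3), there is a spectral sequence
    \[E_2^{a,b}=H^a_c(U;\cH_{-b}(\kk))\Longrightarrow H_{-a-b}(U;\kk).\]
    Its terms vanish if $a>d$ or $b>-m$.
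    So the term at $(d,-m)$ survives and is the only one in its total degree, which gives
    \[H_{m-d}(U;\kk)\cong H^d_c(U;\kk)^{r}\neq 0.\]
    Thus $m\geq d$, and $m=d$ by \eqref{equation:top}.
    The left-hand side is then $H_0(U;\kk)=\kk$, so $r=1$.
  \end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theorem:fields}]
  Let $d=\dim_\kk X$.
  Since $\cH_d(\kk)\neq 0$, Proposition~\ref{proposition:low-degrees} gives $d\geq 3$.
  If $\cH_3(\kk)\neq 0$, then Propositions~\ref{proposition:low-degrees}, \ref{proposition:finite}, and~\ref{proposition:bredon} show that $d=3$ and that $\cH_3(\kk)$ is locally constant of rank one.
  For $d=3$ the sheaf $\cH_3(\kk)$ is indeed nonzero, and the higher sheaves vanish by \eqref{equation:top}.
  For $d\geq 4$ it must be zero.
\end{proof}

\subsection{Integer Coefficients}

It remains to pass from fields to the integers.
This needs an argument, because a subgroup of $\mathbb Q$ can be one-dimensional over every prime field without being cyclic.
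Once more, we realize the stalk as the image of a structure map.
The result is the first part of our main theorem.

\begin{theorem}
  Every homogeneous ENR of dimension three is a generalized $3$-manifold.

  \begin{proof}
    By Proposition~\ref{proposition:low-degrees} and \eqref{equation:top}, we have $\cH_j(\ZZ)=0$ for $j\neq 3$.
    Write $\cZ=\cH_3(\ZZ)$ and fix $x\in X$.
    The universal coefficient theorem gives $\cH_3(R)\cong\cZ\otimes R$ for every $R$, as well as
    \[\operatorname{Tor}(\cZ_x,\FF_p)\cong H_4(X\,|\,x;\FF_p)=0\]
    for every prime $p$.
    So the stalks of $\cZ$ are torsion-free.
    They have rank one by Theorem~\ref{theorem:fields} for $\kk=\mathbb Q$, since $3\leq\dim_{\mathbb Q}X\leq\dim X=3$.

    Choose a connected open neighborhood $U$ of $x$ and a section $s\in\Gamma(U;\cZ)$ with $s(x)\neq 0$.
    We claim that $\Gamma(U;\cZ)\to\cZ_x$ is surjective.
    Given $z\in\cZ_x$, there are integers $a\geq 1$ and $b$ with $az=b\,s(x)$.
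    The reduction of $bs$ modulo $a$ is a section of $\cH_3(\ZZ/a)$ that vanishes at $x$.
    By Proposition~\ref{proposition:continuation}, it vanishes on all of $U$.
    Thus $bs$ is locally divisible by $a$.
    The local quotients are unique because $\cZ$ is torsion-free, so they glue to a section over $U$, whose germ at $x$ is $z$.
    This proves the claim.

    Now let $U'\Subset U$ be a neighborhood of $x$, and let $M$ be the image of $H^3_c(U';\ZZ)\to H^3_c(U;\ZZ)$.
    It is finitely generated by Lemma~\ref{lemma:wilder}.
    By \eqref{equation:top}, the restriction $\Gamma(U;\cZ)\to\Gamma(U';\cZ)$ factors through the finitely generated group $\Hom(M,\ZZ)$, and hence so does the surjection $\Gamma(U;\cZ)\to\cZ_x$.
    Therefore $\cZ_x$ is finitely generated, torsion-free, and of rank one, that is, $\cZ_x\cong\ZZ$.
  \end{proof}
\end{theorem}

\section{Applications}

\subsection{Cyclicity and Separation}

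We first deduce (P2).

\begin{corollary}\label{corollary:cyclic}
  A compact homogeneous ANR $X$ of dimension three has $H^3(X;\ZZ)\neq 0$.
  In particular, it is not contractible, and so it is not an absolute retract.

  \begin{proof}
    We may assume that $X$ is connected.
    As shown in the proof of Theorem~\ref{theorem:fields}, the sheaf $\cH_3(\FF_2)$ is locally constant of rank one.
    It is constant, since $\FF_2$ has no nontrivial linear automorphisms.
    So it has a nonzero global section, and $H^3(X;\FF_2)\neq 0$ by \eqref{equation:top}.
    Finally, $H^3(X;\FF_2)\cong H^3(X;\ZZ)\otimes\FF_2$ because $H^4(X;\ZZ)=0$.
  \end{proof}
\end{corollary}

Together with the result of \cite{BB65} in dimensions one and two, this shows that a homogeneous compact absolute retract with more than one point has dimension at least four.
For (P3), we use the following result.

\begin{theorem}[Yokoi \cite{Yok03}]
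  Let $X$ be a compact, connected, homogeneous ANR of finite dimension $n$ with $\check H^n(X;\ZZ)\neq 0$.
  Then no compact subset $A$ with $\check H^{n-1}(A;\ZZ)=0$ separates $X$.
\end{theorem}

\v Cech and singular cohomology agree for ANRs, so Corollary~\ref{corollary:cyclic} verifies the hypothesis for $n=3$.
This proves (P3) and completes the proof of Theorem~\ref{theorem:main}.

\subsection{Dimension Four}

In the next dimension, our results reduce the homological problem to a single group.

\begin{corollary}
  Let $X$ be a homogeneous ENR of dimension four, let $x\in X$, and let $\kk$ be a field with $\dim_\kk X=4$; at least one such field exists.
  Then $H_j(X\,|\,x;\kk)=0$ for $j\neq 4$, and $H_4(X\,|\,x;\kk)$ is either one-dimensional or infinite-dimensional.

  \begin{proof}
    The field exists by Lemma~\ref{lemma:good-field}.
    The vanishing follows from Theorem~\ref{theorem:fields} and \eqref{equation:top}.
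    The last statement is Proposition~\ref{proposition:bredon}.
  \end{proof}
\end{corollary}

\begin{remark}\label{remark:limits}
  We cannot exclude the infinite-dimensional case.
  The proof of Lemma~\ref{lemma:arc} moves local homology from degree $j$ to degree $j-1$, while Proposition~\ref{proposition:rank-bound} controls degree two only.
  To reach $j=4$, one would need a version of Proposition~\ref{proposition:singularities} for $H^2_A$, and unique continuation of sections gives no such control.

  The same threshold appears in a classical setting, which we mention only as an analogy.
  For $d=3$, the complex $Q$ satisfies Poincar\'e duality in dimension two.
  Light open maps cannot raise the dimension of a surface \cite{Why42}, whereas they can raise the dimension of a $3$-manifold \cite{Wal76}.
\end{remark}

\end{document}
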